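\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]

\begin{document}

\title[Generic Singular Spectrum in Two Dimensions]{Generic Singular Spectrum For Ergodic Schr\"odinger Operators in Two Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study Schr\"odinger operators on $\ell^2(\Z^2)$ whose potential is obtained by sampling a continuous function $f$ along the orbits of a free ergodic $\Z^2$-action. We prove that for generic $f$, and at every non-zero coupling, there is no absolutely continuous spectrum. Likewise, a generic bounded potential on $\Z^2$ has purely singular spectrum. Kotani theory, which is not available here, is replaced by a lower bound for the fluctuations of the Green function under a weak random perturbation of an arbitrary background.
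\end{abstract}

\maketitle

\section{Introduction}

Let $T$ be an action of $\Z^2$ by homeomorphisms of a compact metric space $\Omega$, and let $\mu$ be an ergodic Borel probability measure for $T$. Our standing hypothesis is that the action is free, that is, $\mu\{\omega : T^x\omega=\omega\}=0$ for every $x\neq 0$. Each $f$ in the Banach space $C(\Omega)$ of real continuous functions gives rise to potentials $V_{f,\omega}(x)=f(T^x\omega)$ and to operators $\Delta+V_{f,\omega}$ on $\ell^2(\Z^2)$, where $(\Delta\psi)(x)$ is the sum of $\psi$ over the four neighbors of $x$. Their absolutely continuous spectrum is the same for $\mu$-a.e.\ $\omega$ (see \cite{cfks}), and we denote it by $\Sigma_{\rm ac}(f)$.

For operators on the line, Avila and Damanik \cite{AD} proved that $\Sigma_{\rm ac}(f)$ is empty for generic $f$, and that the same is true of $\Sigma_{\rm ac}(\lambda f)$ for almost every $\lambda>0$. Their argument rests on the description of $\Sigma_{\rm ac}$ by the Lyapunov exponent and on Kotani's theorem about finitely valued potentials \cite{K}. Neither tool has a known counterpart on $\Z^2$. There, absolutely continuous spectrum has been excluded for particular models, such as strong random potentials \cite{AM,FMSS}, strong analytic quasiperiodic potentials \cite{BGS}, and certain separable potentials \cite{DFG}. The recent preprint \cite{O2} announces pure point spectrum for independent, uniformly distributed potentials at every disorder.

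A genericity theorem asks for something different. One has to destroy the absolutely continuous spectrum of an \emph{arbitrary} given potential, about whose eigenfunctions nothing is known, by a perturbation that is uniformly as small as one likes. We show that in two dimensions this can always be done.

\begin{theorem}\label{main}
For all $f$ in a residual subset of $C(\Omega)$, we have $\Sigma_{\rm ac}(\lambda f)=\emptyset$ for every $\lambda\in\R\setminus\{0\}$.
\end{theorem}

\begin{rem}
The theorem covers quasiperiodic potentials with any number of frequencies and with no arithmetic condition beyond freeness, as well as skew-shifts, tiling systems and Bernoulli shifts. We know of no earlier result that applies to a general $\Z^2$-action.
\end{rem}

\begin{rem}
Freeness cannot be dropped. If $T^{(0,1)}$ is the identity, then the variables separate, the spectral measures are convolutions with those of the free operator on $\Z$, and the spectrum is purely absolutely continuous for every $f$. Free actions also admit non-constant $f$ with purely absolutely continuous spectrum. For example, take a product of two Diophantine rotations and $f(\omega)=f_1(\omega_1)+f_2(\omega_2)$ with $f_1$ analytic and small, and apply \cite{BJ}.
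\end{rem}

There is a companion result without dynamics. Below, $\ell^\infty(\Z^2)$ and $c_0(\Z^2)$ consist of real functions and carry the uniform norm.

\begin{theorem}\label{main2}
For generic $V\in\ell^\infty(\Z^2)$, the operator $\Delta+V$ has purely singular spectrum. Moreover, for every $V\in\ell^\infty(\Z^2)$ and generic $W\in c_0(\Z^2)$, the operator $\Delta+V+W$ has purely singular spectrum.
\end{theorem}

In $\ell^\infty(\Z)$ the generic spectral type is even pure point \cite{AD2}. In higher dimensions, the Wonderland theorem \cite{S} gives generic singular spectrum in the topology of pointwise convergence, where one may change the potential at will near infinity. It gives no density in the uniform topology. For decaying perturbations of the free Laplacian, see \cite{BY}.

Both theorems are deduced from a quantitative statement about one explicit random potential. Given $\eps>0$, let
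\begin{equation}\label{W}
W(x)=\eps\,\xi_x+s_{x_1}+t_{x_2},\qquad x=(x_1,x_2)\in\Z^2,
\end{equation}
where the $\xi_x$ are fair signs, the $s_j$ and $t_j$ are uniform on $[-\eps,\eps]$, and all these variables are independent. The law of $W$ is translation invariant, and $\|W\|_\infty\le3\eps$.

\begin{theorem}\label{main3}
Let $A$ be any bounded real symmetric matrix of finite range on $\Z^2$, for instance $A=\Delta+V$ with $V\in\ell^\infty(\Z^2)$. For every $\eps>0$, the operator $A+W$ almost surely has purely singular spectrum.
\end{theorem}

This supports, on every background, the prediction of \cite{AALR} that weak disorder leaves no metallic phase in two dimensions. For its own model the conclusion of \cite{O2} is stronger than ours, but it is stated for $A=\Delta$ only. We make no use of it.

Here is the idea of the proof. Send a wave into the lattice at the origin and let $S$ be the reflection coefficient. Absolutely continuous spectrum means that $|S|<1$, so that some flux crosses every square ring around the origin. Since $A$ is symmetric, the response of $S$ to the sign $\xi_x$ is essentially the \emph{square} of the wave at $x$. Thus the responses on a ring of radius $r$ should have total size at least of the order of the flux, and should contribute at least $c/r$ to the variance of $S$. As $S$ is bounded and $\sum 1/r=\infty$, this is impossible. The difficulty is that the responses have to be averaged over the potential outside the ring, and might then cancel. The variables $s_j,t_j$ are there to rule this out. They let us shift the potential on a whole ring by a common amount $\tau$. For large imaginary $\tau$ the ring is opaque, and there is no cancellation. We return to small real $\tau$ by subharmonicity, with constants that do not depend on the length of the ring.

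Several of these ingredients have a history. Trading randomness for a complex shift of the potential goes back to Lloyd \cite{L}; see \cite{Sa} for a recent dynamical version. Bounding a variance from below by first order responses is a device of Aizenman and Wehr \cite{AW}, and the divergent series is the one in the recurrence criterion of Nash-Williams \cite{NW}. Absorption identities, complex symmetry and analytic dependence on a common shift also play a role in the multiscale scheme of \cite{O2}. The passage to the real axis through a triangle, and the form of the Baire argument, are borrowed from \cite{AD}.

\section{A Variance Estimate}

We write $|x|=\max\{|x_1|,|x_2|\}$ and $\Lambda_r=\{x\in\Z^2:|x|\le r\}$. The restriction of a vector $\psi$ to a set $X$ is $\psi_X$, the blocks of a matrix $A$ are $A_{XY}$, and $P_x$ is the orthogonal projection onto $\delta_x$. Inner products are linear in the second argument.

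For a bounded self-adjoint $H$, a site $y$, and $z=E+i\eta$ with $\eta>0$, set
\[
F=\langle\delta_y,(H-z)^{-1}\delta_y\rangle,\qquad S(H,y;z)=\frac{1+iF}{1-iF}.
\]
Then $|S|\le1$ and $1-|S|^2=4\im F/|1-iF|^2$. With the probability measure $d\nu(E)=dE/(\pi(1+E^2))$, define
\[
M_\eta(H,y)=\int_\R\bigl(1-|S(H,y;E+i\eta)|^2\bigr)\,d\nu(E)\in[0,1].
\]
For almost every $E$, the function $F$ has a finite limit as $\eta\downarrow0$, and $\pi^{-1}\im F$ tends to the density of the absolutely continuous part of the spectral measure of $\delta_y$. Hence $M_0(H,y)=\lim_{\eta\downarrow0}M_\eta(H,y)$ exists, and
\begin{equation}\label{crit}
\sigma_{\rm ac}(H)=\emptyset\quad\Longleftrightarrow\quad M_0(H,y)=0\text{ for every }y\in\Z^2 .
\end{equation}
Since $|dS/dF|\le2$ in the upper half-plane, $1-|S|^2$ is a $4$-Lipschitz function of $F$. In particular,
\begin{equation}\label{lip}
|M_\eta(H,y)-M_\eta(H',y)|\le4\eta^{-2}\|H-H'\|.
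\end{equation}

We will use the following standard facts. Let $L=B-iq$ on $\ell^2(X)$, where $B$ is bounded and self-adjoint and $q$ is a bounded function with $\inf q>0$. Then $L$ is invertible, and $\phi=L^{-1}u$ satisfies
\begin{equation}\label{ward0}
\sum_{x\in X}q(x)|\phi(x)|^2=\im\langle u,\phi\rangle .
\end{equation}
If $u$ is supported in a set $Z$ on which $q\ge K>0$, the right side is at most $\|u\|\,\|\phi_Z\|$, and therefore
\begin{equation}\label{absorb}
\|\phi_Z\|\le\frac{\|u\|}{K},\qquad\sum_{x\in X}q(x)|\phi(x)|^2\le\frac{\|u\|^2}{K}.
\end{equation}

Fix $J,\eps>0$ and an integer $\rho\ge1$. In this section and the next, constants depend only on $J$, $\eps$ and $\rho$. Let $\mathcal A(J,\rho)$ be the class of bounded real symmetric matrices $A$ on $\Z^2$ such that $A(x,y)=0$ for $|x-y|>\rho$ and the off-diagonal part of $A$ has norm at most $J$. This class is preserved by translations and by the addition of bounded real potentials.

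We now describe the situation on a single ring. Let $r\ge0$ be an integer, and put
\[
\Lambda=\Lambda_r,\qquad\Gamma=\Lambda_{r+\rho}\setminus\Lambda_r,\qquad\Gamma'=\Lambda_{r+2\rho}\setminus\Lambda_{r+\rho}.
\]
Let $A\in\mathcal A(J,\rho)$, and let $\chi:\Z^2\to[0,2]$ satisfy $\chi=0$ on $\Lambda$ and $\chi\ge1$ on $\Gamma\cup\Gamma'$. Let $\xi_x$, $x\in\Gamma$, be independent fair signs. Let $U$ be a bounded real random potential that vanishes on $\Lambda\cup\Gamma$ and is independent of the signs. Consider
\begin{equation}\label{Htau}
H(\tau)=A-\tau\chi+\eps\sum_{x\in\Gamma}\xi_xP_x+U .
\end{equation}
Fix $z=E+i\eta$ with $0<\eta\le1$. For real $\tau$, write
\[
S(\tau)=S(H(\tau),0;z),\qquad h_x(\tau)=\E[\xi_xS(\tau)],\quad x\in\Gamma,
\]
where $\E$ is the expectation over the signs and $U$. Finally, let $I=[-\eps/2,\eps/2]$ and
\begin{equation}\label{theta}
\theta=\min\Bigl\{1,\ \frac{16\,\eta}{\dist(E,\sigma(A_{\Lambda\Lambda}))^2}\Bigr\}.
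\end{equation}

\begin{lemma}\label{L1}
There are constants $C<\infty$ and $p\in(0,1)$, depending only on $J$ and $\eps$, such that
\[
\frac1\eps\int_I\E\bigl[1-|S(\tau)|^2\bigr]\,d\tau\le C\theta+C\Bigl(\frac{|\Gamma|}{\eps}\int_I\sum_{x\in\Gamma}|h_x(\tau)|^2\,d\tau\Bigr)^{p/2}.
\]
\end{lemma}

\begin{proof}
\emph{Step 1: complex shifts.} For $\im\tau\ge0$, let
\[
L(\tau)=H(\tau)-z-iP_0,\qquad\psi=L(\tau)^{-1}\delta_0 .
\]
For real $\tau$, the resolvent identity gives $\psi(0)=F/(1-iF)$, so that $S(\tau)=1+2i\psi(0)$. We use this formula to extend $S$, and with it $h_x$, to $\im\tau\ge0$. The extensions are holomorphic for $\im\tau>0$ and continuous up to the real axis. Since $1-|S|^2=4(\im\psi(0)-|\psi(0)|^2)$, identity \eqref{ward0} becomes
\begin{equation}\label{ward}
1-|S(\tau)|^2=4\sum_{x\in\Z^2}\bigl(\eta+\chi(x)\im\tau\bigr)|\psi(x)|^2 .
\end{equation}
In particular, $|S(\tau)|\le1$ and $\|\psi_\Gamma\|^2\le1/(4\im\tau)$.

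For $x\in\Gamma$, let $\psi^x$ and $S^x$ be obtained from $\psi$ and $S$ by reversing the sign $\xi_x$. Note that $\psi^x$ has the same law as $\psi$. The matrix $L(\tau)$ equals its transpose, so the $(0,x)$ entry of its inverse is $\psi(x)$. The resolvent identity therefore yields $S-S^x=-4i\eps\,\xi_x\psi(x)\psi^x(x)$, and
\begin{equation}\label{response}
h_x(\tau)=\tfrac12\E[\xi_x(S-S^x)]=-2i\eps\,\E[\psi(x)\psi^x(x)].
\end{equation}
Write $\|h(\tau)\|_1=\sum_{x\in\Gamma}|h_x(\tau)|$. By the Cauchy-Schwarz inequality,
\begin{equation}\label{upper}
\|h(\tau)\|_1\le2\eps\,\E\|\psi_\Gamma\|^2\le\frac{\eps}{2\im\tau}.
\end{equation}

\emph{Step 2: an opaque ring.} In this step $\tau=iK$, where $K=10(1+\eps)+J^2$, and $L=L(iK)$. Let $X=\Lambda\cup\Gamma$ and $Y=\Z^2\setminus X$. The only entries of $A$ between $X$ and $Y$ join $\Gamma$ to $\Gamma'$. Hence $L_{YY}\psi_Y=-A_{Y\Gamma}\psi_\Gamma$, and the right side is supported in $\Gamma'$. By \eqref{absorb},
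\begin{equation}\label{outside}
\|\psi_{\Gamma'}\|\le\frac JK\|\psi_\Gamma\|,\qquad\sum_{x\in Y}(\eta+K\chi(x))|\psi(x)|^2\le\frac{J^2}{K}\|\psi_\Gamma\|^2\le\|\psi_\Gamma\|^2 .
\end{equation}
Introduce the non-random objects
\[
L^0=(A-z-iK\chi-iP_0)_{XX},\qquad\phi=(L^0)^{-1}\delta_0,\qquad\beta=\|\phi_\Gamma\|.
\]
On $X$ we have $L^0(\phi-\psi_X)=u$, where
\[
u=\eps\sum_{x\in\Gamma}\xi_x\psi(x)\delta_x+A_{\Gamma\Gamma'}\psi_{\Gamma'} .
\]
This vector is supported in $\Gamma$, and $\|u\|\le(\eps+1)\|\psi_\Gamma\|$ by \eqref{outside}. Now \eqref{absorb} gives $\|\psi_\Gamma-\phi_\Gamma\|\le\frac1{10}\|\psi_\Gamma\|$. Thus, for every realization of the signs and of $U$,
\begin{equation}\label{close}
\|\psi_\Gamma\|\le\tfrac{10}9\beta,\qquad\|\psi_\Gamma-\phi_\Gamma\|\le\tfrac19\beta .
\end{equation}
Decompose
\[
\psi(x)\psi^x(x)-\phi(x)^2=(\psi(x)-\phi(x))\,\psi^x(x)+\phi(x)\,(\psi^x(x)-\phi(x)).
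\]
We apply the Cauchy-Schwarz inequality to the sum over $x$ and the expectation together, and use that $\psi^x(x)$ and $\psi(x)$ have the same law. By \eqref{close},
\[
\sum_{x\in\Gamma}\bigl|\E[\psi(x)\psi^x(x)]-\phi(x)^2\bigr|\le\bigl(\tfrac19\cdot\tfrac{10}9+\tfrac19\bigr)\beta^2\le\tfrac12\beta^2 .
\]
Since $\sum_{x\in\Gamma}|\phi(x)^2|=\beta^2$, we conclude from \eqref{response} that
\begin{equation}\label{lower}
\|h(iK)\|_1\ge\eps\beta^2 .
\end{equation}

Next we compare $\beta^2$ with the flux. On $\Lambda$, the equation for $\psi$ reads
\[
(A_{\Lambda\Lambda}-z)\psi_\Lambda=\tfrac12(1+S(iK))\,\delta_0-A_{\Lambda\Gamma}\psi_\Gamma .
\]
The right side has norm at most $1+J/(2\sqrt K)\le2$. So the part of \eqref{ward} coming from $\Lambda$, namely $4\eta\|\psi_\Lambda\|^2$, is at most $16\eta/\dist(E,\sigma(A_{\Lambda\Lambda}))^2$. It is also at most $1$, hence at most $\theta$. The parts coming from $\Gamma$ and $Y$ add up to at most $4(2K+2)\|\psi_\Gamma\|^2$, by \eqref{outside}. Using $K\ge10$, \eqref{close} and \eqref{lower}, we obtain for every realization
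\begin{equation}\label{flux}
1-|S(iK)|^2\le\theta+12K\beta^2\le\theta+\frac{12K}{\eps}\|h(iK)\|_1 .
\end{equation}

\emph{Step 3: back to real shifts.} The function $1-|S(\tau)|^2$ is bounded, non-negative and superharmonic in the upper half-plane, so it dominates the Poisson integral of its boundary values. The Poisson kernel at $iK$ is bounded below on $I$. Therefore
\begin{equation}\label{poisson}
\frac1\eps\int_I\bigl(1-|S(\tau)|^2\bigr)\,d\tau\le C\bigl(1-|S(iK)|^2\bigr).
\end{equation}

Let $\mathcal T$ be the triangle with base $I$ and third vertex $2iK$, and let
\[
g(\tau)=|\tau^2-\eps^2/4|\cdot\|h(\tau)\|_1 .
\]
This is the norm of a holomorphic vector function, so $\log g$ is subharmonic in the interior of $\mathcal T$. Moreover, $g$ is continuous on $\mathcal T$. On the two slanted sides we have $|\tau^2-\eps^2/4|\le C\im\tau$, and hence $g\le C$ there by \eqref{upper}.

Let $\mathfrak m$ be the harmonic measure of $\mathcal T$ seen from $iK$, and let $p=\mathfrak m(I)\in(0,1)$. By comparison with the half-plane, $d\mathfrak m\le d\tau/(\pi K)$ on $I$; see \cite[Chapter~4]{R}. Subharmonicity and Jensen's inequality give
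\[
\log g(iK)\le C+\int_I\log g\,d\mathfrak m\le C+p\log\Bigl(\frac1p\int_Ig\,d\mathfrak m\Bigr).
\]
Consequently,
\begin{equation}\label{twoconst}
\|h(iK)\|_1\le C\Bigl(\frac1\eps\int_I\|h(\tau)\|_1\,d\tau\Bigr)^p\le C\Bigl(\frac{|\Gamma|}\eps\int_I\sum_{x\in\Gamma}|h_x(\tau)|^2\,d\tau\Bigr)^{p/2}.
\end{equation}
The lemma follows on combining \eqref{poisson}, \eqref{flux} and \eqref{twoconst} and taking expectations.
\end{proof}

\section{Perturbation by Random Potentials}

We now add up the contributions of disjoint rings. From here on, $\E$ is the expectation over the potential $W$ in \eqref{W}.

\begin{lemma}\label{L2}
There is a constant $C=C(J,\eps,\rho)$ such that for all $A\in\mathcal A(J,\rho)$, $y\in\Z^2$ and $0<\eta\le1/2$,
\[
\E\,M_\eta(A+W,y)\le C\,|\log\eta|^{-p/2}.
\]
\end{lemma}

\begin{proof}
By translation we may take $y=0$. Fix $E$ for the moment, and write $S=S(A+W,0;E+i\eta)$ and $D=1-|S|^2$. For $k\ge1$, let
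\[
r_k=2\rho k,\qquad\Gamma_k=\Lambda_{r_k+\rho}\setminus\Lambda_{r_k},\qquad Z_k=\{j\in\Z:r_k<|j|\le r_{k+1}\}.
\]
Let $\mathcal F_k$ be the $\sigma$-algebra generated by the $\xi_x$ with $|x|\le r_k$ and the $s_j,t_j$ with $|j|\le r_k$. Let $\mathcal G_k$ be generated by $\mathcal F_k$ and the $s_j,t_j$ with $j\in Z_k$. Then $\mathcal G_k\subset\mathcal F_{k+1}$. Put
\[
h_x=\E[\xi_xS\mid\mathcal G_k]\quad(x\in\Gamma_k),\qquad\sigma_k=\sum_{x\in\Gamma_k}\E|h_x|^2 .
\]
The random variables $\xi_xh_x$, $x\in\bigcup_k\Gamma_k$, are mutually orthogonal. Indeed, if $x\in\Gamma_k$, $x'\in\Gamma_l$, $k\le l$ and $x\ne x'$, then $\xi_{x'}$ has mean zero and is independent of $(\xi_x,h_x,h_{x'})$. Also $\E[\xi_x\overline{h_x}S]=\E|h_x|^2$. Bessel's inequality thus gives
\begin{equation}\label{bessel1}
\sum_{k\ge1}\sigma_k\le\E|S|^2\le1 .
\end{equation}

To apply Lemma~\ref{L1}, we extract a common shift from the $m=8\rho$ variables $s_j,t_j$, $j\in Z_k$. List them as $u_1,\dots,u_m$, and set $\tau=-u_1$ and $w_l=u_l-u_1$, so that $u_l=w_l-\tau$ and $w_1=0$. Let $\mathcal E_k$ be the event that $\tau,w_2,\dots,w_m$ all lie in $I$. The change of variables preserves volume, and $I^m$ corresponds to a subset of $[-\eps,\eps]^m$. So $\mathcal E_k$ has probability $2^{-m}$, and conditionally on $\mathcal E_k$ the variables $\tau,w_2,\dots,w_m$ are independent and uniform on $I$.

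Condition on $\mathcal F_k$, on $\mathcal E_k$, and on $w_2,\dots,w_m$. Then $A+W$ has the form \eqref{Htau}, with $r=r_k$ and
\[
\chi(x)=1_{Z_k}(x_1)+1_{Z_k}(x_2).
\]
The terms of $W$ that we have fixed are absorbed into $A$, which stays in $\mathcal A(J,\rho)$. The potential $U$ collects the $\eps\xi_x$ with $|x|>r_k+\rho$ and the $s_j,t_j$ with $|j|>r_{k+1}$, all of which act outside $\Lambda_{r_k+\rho}$. The function $\chi$ vanishes on $\Lambda_{r_k}$ and is at least $1$ on $\Lambda_{r_{k+1}}\setminus\Lambda_{r_k}$, as required. The quantity $h_x(\tau)$ of Lemma~\ref{L1} is the present $h_x$. We apply that lemma, average over the conditioning with the help of Jensen's inequality, and use $|\Gamma_k|\le Ck$. The result is
\begin{equation}\label{stage}
\E[1_{\mathcal E_k}D]\le C\,\E\theta_k+C(k\sigma_k)^{p/2},
\end{equation}
where $\theta_k$ is given by \eqref{theta} for the restriction of $A+W$ to $\Lambda_{r_k}$.

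Let $\gamma_k=\E[(1_{\mathcal E_k}-2^{-m})D]$. The events $\mathcal E_k$ are independent, so a second application of Bessel's inequality gives
\begin{equation}\label{bessel2}
\sum_{k\ge1}\gamma_k^2\le\E D^2\le1 .
\end{equation}
We have $2^{-m}\E D=\E[1_{\mathcal E_k}D]-\gamma_k$ and $|\gamma_k|\le|\gamma_k|^p$. Hence \eqref{stage} implies
\[
\E D\le C\,\E\theta_k+C\bigl(k(\sigma_k+\gamma_k^2)\bigr)^{p/2}\qquad\text{for every }k\ge1 .
\]

Finally we integrate over $E$. The restriction to $\Lambda_{r_k}$ has at most $Ck^2$ eigenvalues, and $\int_\R\min\{1,16\eta/t^2\}\,dt=16\sqrt\eta$. So $\int\theta_k\,d\nu\le Ck^2\sqrt\eta$. With $b_k=\int(\sigma_k+\gamma_k^2)\,d\nu$, Jensen's inequality gives
\[
\E\,M_\eta(A+W,0)\le Ck^2\sqrt\eta+C(kb_k)^{p/2}.
\]
By \eqref{bessel1} and \eqref{bessel2}, $\sum_kb_k\le2$. On the other hand, the sum of $1/k$ over $1\le k\le\eta^{-1/8}$ is at least $|\log\eta|/8$. Therefore some $k$ in this range satisfies $kb_k\le16/|\log\eta|$. For this $k$ we also have $k^2\sqrt\eta\le\eta^{1/4}$, and the lemma follows.
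\end{proof}

\begin{proof}[Proof of Theorem~\ref{main3}]
The matrix $A$ belongs to some $\mathcal A(J,\rho)$. By Lemma~\ref{L2} and dominated convergence, $\E\,M_0(A+W,y)=0$ for each $y$. Now apply \eqref{crit}.
\end{proof}

\section{Approximation along Rokhlin Towers}

It remains to reproduce large pieces of $W$ by means of a continuous sampling function. Since $\Delta+\lambda V=\lambda(\lambda^{-1}\Delta+V)$, it is convenient to put the coupling constant in front of $\Delta$. We first note that $M_\eta$ is almost local.

\begin{lemma}\label{L3}
Given $\eta,\delta,b>0$, there is an integer $R$ with the following property. If $H=\kappa\Delta+V$ and $H'=\kappa\Delta+V'$ are self-adjoint with norm at most $b$, and $V=V'$ on $y+\Lambda_R$, then $|M_\eta(H,y)-M_\eta(H',y)|\le\delta$.
\end{lemma}

\begin{proof}
The two spectral measures of $\delta_y$ are probability measures on $[-b,b]$ with the same moments up to order $R$. Let $d_R(E)$ be the uniform distance on $[-b,b]$ from $t\mapsto(t-E-i\eta)^{-1}$ to the polynomials of degree at most $R$. The two functions $F$ differ by at most $2d_R(E)$, so the difference in question is at most $\int\min\{1,8d_R\}\,d\nu$. This tends to zero as $R\to\infty$, by the Weierstrass theorem and dominated convergence.
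\end{proof}

We will use the Rokhlin lemma for free measure preserving $\Z^2$-actions \cite{Co,KW}. It states that for every $N\ge1$ and $\delta>0$ there is a Borel set $B\subset\Omega$ such that the sets $T^xB$, $x\in Q_N=\{0,\dots,N-1\}^2$, are pairwise disjoint and their union has measure greater than $1-\delta$. By inner regularity of $\mu$, we may take $B$ compact. For $\eta\ge0$, $\kappa\in\R$ and $f\in C(\Omega)$, define
\[
\mathcal M_\eta(\kappa,f)=\int_\Omega M_\eta(\kappa\Delta+V_{f,\omega},0)\,d\mu(\omega).
\]

\begin{lemma}\label{L4}
Let $f\in C(\Omega)$, $n\ge1$, $\eps>0$ and $0<\delta<1/2$. There are $\eta\in(0,\delta)$ and $\tilde f\in C(\Omega)$ such that $\|\tilde f-f\|_\infty\le3\eps$ and $\mathcal M_\eta(\kappa,\tilde f)\le7\delta$ for all $\kappa\in[-n,n]$.
\end{lemma}

\begin{proof}
The operators $\kappa\Delta+V_{f,\omega}$ with $|\kappa|\le n$ all belong to $\mathcal A(4n,1)$. By Lemma~\ref{L2}, we can fix $\eta\in(0,\delta)$ such that
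\[
\E\,M_\eta(\kappa\Delta+V_{f,\omega}+W,y)\le\delta\qquad\text{for all }|\kappa|\le n,\ \omega\in\Omega,\ y\in\Z^2 .
\]
Take $R$ from Lemma~\ref{L3} with $b=4n+\|f\|_\infty+3\eps$. Let $\mathcal K\subset[-n,n]$ be a finite set that is $\delta\eta^2/16$-dense. By \eqref{lip}, it suffices to obtain the bound $6\delta$ for $\kappa\in\mathcal K$. Choose $N$ so large that
\[
4R/N\le\delta,\qquad2(4R+1)|\mathcal K|<\delta^2N,
\]
and let $B$ be a compact base of a Rokhlin tower for $N$ and $\delta$.

For $y\in Q_N$ and $\kappa\in\mathcal K$, consider the random variable
\[
Y_{y,\kappa}=\frac1{\mu(B)}\int_BM_\eta\bigl(\kappa\Delta+V_{f,\omega}+1_{y+\Lambda_R}W,\,y\bigr)\,d\mu(\omega)\in[0,1].
\]
By Lemma~\ref{L3}, $\E Y_{y,\kappa}\le2\delta$. Moreover, $Y_{y,\kappa}$ and $Y_{y',\kappa}$ are independent whenever both $|y_1-y_1'|>2R$ and $|y_2-y_2'|>2R$. So the average of $Y_{y,\kappa}$ over $y\in Q_N$ has variance at most $2(4R+1)/N$. By Chebyshev's inequality and the choice of $N$, there is a realization of $W$ for which
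\begin{equation}\label{good}
\frac1{N^2}\sum_{y\in Q_N}Y_{y,\kappa}\le3\delta\qquad\text{for every }\kappa\in\mathcal K .
\end{equation}

Fix this realization. The sets $T^xB$, $x\in Q_N$, are compact and disjoint. By the Tietze extension theorem, there is $g\in C(\Omega)$ with $\|g\|_\infty\le3\eps$ and $g=W(x)$ on $T^xB$ for each $x\in Q_N$. Let $\tilde f=f+g$. For $\omega\in B$ we then have $V_{\tilde f,\omega}=V_{f,\omega}+W$ on $Q_N$. If $y+\Lambda_R\subset Q_N$, covariance and Lemma~\ref{L3} yield
\begin{align*}
\int_{T^yB}M_\eta(\kappa\Delta+V_{\tilde f,\omega},0)\,d\mu(\omega)&=\int_BM_\eta(\kappa\Delta+V_{\tilde f,\omega},y)\,d\mu(\omega)\\
&\le\mu(B)\,(Y_{y,\kappa}+\delta).
\end{align*}
Since $N^2\mu(B)\le1$, these levels contribute at most $4\delta$ to $\mathcal M_\eta(\kappa,\tilde f)$, by \eqref{good}. The other levels have total measure at most $4R/N\le\delta$, and the complement of the tower has measure less than $\delta$. This gives the bound $6\delta$.
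\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
For $n\ge1$, let $\mathcal O_n$ be the set of $f\in C(\Omega)$ for which there is $\eta\in(0,1/n)$ with
\[
\max_{|\kappa|\le n}\mathcal M_\eta(\kappa,f)<1/n .
\]
This set is open by \eqref{lip} and dense by Lemma~\ref{L4}. Suppose that $f$ lies in the residual set $\bigcap_n\mathcal O_n$, and let $\lambda\ne0$ and $\kappa=1/\lambda$. Then $\liminf_{\eta\downarrow0}\mathcal M_\eta(\kappa,f)=0$, so $\mathcal M_0(\kappa,f)=0$ by dominated convergence. Since $\mu$ is invariant, it follows that for $\mu$-a.e.\ $\omega$ we have $M_0(\kappa\Delta+V_{f,\omega},y)=0$ for all $y$. By \eqref{crit}, $\Sigma_{\rm ac}(\lambda f)=\emptyset$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
For $n\ge2$ and $y\in\Z^2$, let $\mathcal O_{n,y}$ be the set of $V\in\ell^\infty(\Z^2)$ such that $M_\eta(\Delta+V,y)<1/n$ for some $\eta\in(0,1/n)$. It is open by \eqref{lip}. Given any $V$ and $\eps>0$, Lemma~\ref{L2} provides $\eta<1/n$ and a realization of $W$ with $M_\eta(\Delta+V+W,y)<1/(2n)$. By Lemma~\ref{L3}, $V+1_{y+\Lambda_R}W\in\mathcal O_{n,y}$ for large $R$. The perturbation has finite support and norm at most $3\eps$. Hence $\mathcal O_{n,y}$ is dense in $\ell^\infty(\Z^2)$, and its intersection with each coset of $c_0(\Z^2)$ is dense in that coset. By \eqref{crit}, every potential in $\bigcap_{n,y}\mathcal O_{n,y}$ has purely singular spectrum.
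\end{proof}

\section{Concluding Remarks}

\begin{rem}
The reality of $A$ was used only in \eqref{response}, and it is essential. If $A$ is merely Hermitian, the response to $\xi_x$ is the product of a wave leaving the origin and a wave arriving there, and the two may live on different parts of the ring. This happens along the edge of a quantum Hall sample. There the absolutely continuous spectrum fills the bulk gap and survives all small bounded potentials \cite{BW}, so Theorem~\ref{main3} fails for such $A$.
\end{rem}

\begin{rem}
The same proof works on the line and on strips $\Z\times\{1,\dots,m\}$, for a free $\Z$-action and $f\in C(\Omega,\R^m)$. One takes $W(j,l)=\eps\xi_{j,l}+s_j$, and the rings have bounded size. For $m=1$ this gives a proof of the theorems of \cite{AD} that does not use Kotani theory, and it replaces ``almost every $\lambda$'' there by ``every $\lambda\ne0$''.
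\end{rem}

\begin{rem}
The dimension entered through the divergence of $\sum_k|\Gamma_k|^{-1}$, which fails on $\Z^d$ for $d\ge3$. In those dimensions weak independent disorder is expected to preserve absolutely continuous spectrum, and a proof for the uniform distribution is announced in \cite{O3}. Thus one should not expect an analogue of Theorem~\ref{main3}. We do not know whether Theorems~\ref{main} and~\ref{main2} remain true for $d\ge3$. It would be very interesting to find a free $\Z^3$-action with an open set of sampling functions that have absolutely continuous spectrum.
\end{rem}

\begin{rem}
We have not shown that the operators in Theorem~\ref{main3} are localized, nor that the theorem holds without the variables $s_j,t_j$. The logarithmic decay in Lemma~\ref{L2} is too slow for the usual finite volume criteria. Independent potentials, on the other hand, allow a common shift of fixed size on a ring only at a cost that is exponential in its length. Neither refinement is needed for the generic statements.
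\end{rem}

\end{document}
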